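\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{assumption}{Assumption}
\newtheorem{corollary}{Corollary}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Poi}{\mathrm{Poi}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\Lip}{\mathcal{F}_{\mathrm{Lip}}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\es}{\varepsilon_\star}

\begin{document}

\title{On the Memory Limitation of Symmetric Property Estimation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For symmetric properties of a distribution on $k$ symbols, the best estimators need fewer samples than the empirical plug-in by a factor of $\log k$. Han showed that adaptive estimators, which commit to one distribution before the property is named, lose this factor at accuracy $\eps\ll n^{-1/3}$, where $n$ is the sample size. These estimators all start from the full table of symbol counts. It has been open how much of the gain survives when the samples arrive as a stream and only $s$ bits can be kept.

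We show that the gain is exactly of order $\log s$. For $\mathrm{polylog}(k/\eps)\le s\le k$, the distance to uniformity and the hardest $1$-Lipschitz property both have sample complexity $\Theta(k/(\eps^2\log s))$. A single adaptive estimator attains this when $\eps\ge s^{-1+\gamma}$, for any fixed $\gamma>0$. Han's threshold is the endpoint $s=k$ of this range. For $\eps\ll s^{-3/2}$, no number of samples makes adaptation possible. For entropy, $\Omega(k/(\eps\log s)+k/(\eps^2s))$ samples are necessary, and this is tight up to a constant in the first term and a polylogarithmic factor in the second. Hence sample-optimal entropy estimation takes $k^{\Theta(1)}$ bits, which answers questions of Acharya, Bhadane, Indyk and Sun. The lower bound also proves, up to one logarithmic factor, the conjecture of Aliakbarpour, McGregor, Nelson and Waingarten on constant-space entropy estimation.
\end{abstract}

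\tableofcontents

\section{Introduction and Main Results}

Suppose that $X_1,\dots,X_n$ are drawn independently from an unknown distribution $p$ on $k$ symbols. Many quantities of interest are symmetric properties of the form
\[
F(p)=\sum_{i=1}^k f(p_i).
\]
Examples are the entropy $H(p)=-\sum_i p_i\log p_i$ and the distance to uniformity $F_{\rm unif}(p)=\sum_i|p_i-1/k|$. The central discovery about these problems is a logarithmic gain over the empirical distribution. At a moderate accuracy $\eps$, the empirical plug-in needs about $k/\eps$ samples for $H$ and $k/\eps^2$ samples for $F_{\rm unif}$. The optimal estimators need $\log k$ times fewer \cite{VV11a,VV11b,JVHW15,WY16,JHW18}.

There are two ways to obtain this gain. A property-specific estimator approximates $f$ by polynomials. This reaches $k/(\eps^2\log k)$ samples for every $1$-Lipschitz $f$ \cite{HO19}. An adaptive estimator computes one distribution $\widehat p$ without knowing $F$ and then reports $F(\widehat p)$. Profile maximum likelihood \cite{OSVZ04,ADOS17,HS21} and local moment matching \cite{HJW18} are of this kind, and they obtain the gain when $\eps\gg n^{-1/3}$. Han \cite{Han21} proved, under a mild condition on $\widehat p$, that no adaptive estimator can keep the gain beyond this threshold.

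Both approaches begin by counting every symbol. On the large alphabets for which they were designed, that table may be too large to store. Entropy can be estimated with a constant number of machine words \cite{ABIS19,AMNW22}, but the known algorithms use at least $k$ samples and so give up the gain altogether. This raises the following question.

\begin{center}
\emph{How much memory does the logarithmic gain require, with and without adaptation?}
\end{center}

For entropy, Acharya, Bhadane, Indyk and Sun \cite{ABIS19} asked whether the optimal sample complexity can be reached with polylogarithmic space, or at least with $k^\alpha$ space for some $\alpha<1$. They also asked for a space lower bound. Aliakbarpour, McGregor, Nelson and Waingarten \cite{AMNW22} conjectured that constant space requires $k/\eps^2$ samples, up to factors polylogarithmic in $1/\eps$.

We show that the gain degrades gradually: with $s$ bits, $\log k$ is replaced by $\log s$. Our contributions are the following.
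\begin{enumerate}
\item We determine the minimax rate with $s$ bits for $F_{\rm unif}$ and for the class of $1$-Lipschitz properties, up to constant factors and at every accuracy. The proof converts moment matching lower bounds into streaming lower bounds.
\item We show that adaptation is free for $\eps\gg 1/s$, a range that at $s=k$ becomes Han's range $\eps\gg n^{-1/3}$. At higher accuracy the price of adaptation is no longer logarithmic. It becomes unbounded.
\item We determine the tradeoff for entropy, up to constants for $\eps\gg1/s$ and up to polylogarithmic factors everywhere. This answers the questions of \cite{ABIS19} and proves the conjecture of \cite{AMNW22} up to one factor of the word length.
\end{enumerate}

Sections \ref{sec:notation}--\ref{sec:related} give the notation, the precise statements and the earlier work. Section \ref{sec:lower} proves the lower bounds, Section \ref{sec:upper} constructs the estimators, and Section \ref{sec:conclusion} lists what remains open.

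\subsection{Notations}\label{sec:notation}
We write $\calM_k$ for the set of distributions on $[k]=\{1,\dots,k\}$, and $\Lip$ for the set of properties $\sum_if(p_i)$ with $f$ being $1$-Lipschitz on $[0,1]$. We put $\Poi(\theta;j)=e^{-\theta}\theta^j/j!$ and $\nabla h(j)=h(j+1)-h(j)$. Logarithms are natural unless a base is shown. The symbols $\lesssim,\gtrsim,\asymp$ hide constants that depend at most on a fixed $\gamma\in(0,1/2]$. Where $\gamma$ does not appear in a statement, take $\gamma=1/2$. The letters $c,C$ denote positive absolute constants that may change from line to line. The symbol $\ll$ is used only informally, for a polynomial gap. Throughout,
\[
\Lambda=\log_2(2nk),\qquad \es=\sqrt{\frac{k}{n\log s}}.
\]

\subsection{Main Results}
An \emph{$s$-bit estimator} reads $X_1,\dots,X_n$ once, in order, and keeps a state in $\{0,1\}^s$. The new state is an arbitrary function of the old state, the current sample, its index, and a random seed $W$ independent of the data. The output is a function of the final state and $W$. The seed and the index are not charged, which makes the lower bounds stronger. Our estimators need only fresh coin flips.

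With all infima taken over $s$-bit estimators, define
\begin{align*}
R_F&=\inf_{\widehat F}\sup_{p\in\calM_k}\E_p|\widehat F-F(p)|,\\
R_{\rm adaptive}&=\inf_{\widehat p}\sup_{F\in\Lip}\sup_{p\in\calM_k}\E_p|F(\widehat p)-F(p)|,\\
R_{\rm sorted}&=\inf_{\widehat p}\sup_{p\in\calM_k}\E_p\sup_{F\in\Lip}|F(\widehat p)-F(p)|.
\end{align*}
These are memory-constrained versions of the three risks compared in \cite{Han21}. By Kantorovich duality, the loss in $R_{\rm sorted}$ is the $\ell_1$ distance between the sorted vectors $\widehat p$ and $p$.

\begin{assumption}\label{assump}
We have $\Lambda^{C_0}\le s\le k$ and $n\ge k/\log s$, where $C_0$ is a large enough constant depending only on $\gamma$.
\end{assumption}

The condition on $n$ says that $\es\le1$. Stopping at $s=k$ loses nothing in the first theorem, because there its rate equals the rate with unlimited memory.

\begin{theorem}\label{thm:lip}
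Under Assumption \ref{assump},
\[
R_{F_{\rm unif}}\asymp\sup_{F\in\Lip}R_F\asymp\sqrt{\frac{k}{n\log s}}.
\]
\end{theorem}

There is no phase transition in Theorem \ref{thm:lip}: with $s$ fixed, the error continues to decay as $n^{-1/2}$. Adaptive estimators behave differently.

\begin{theorem}\label{thm:adaptive}
Under Assumption \ref{assump},
\[
\es+s^{-3/2}\lesssim R_{\rm adaptive}\le R_{\rm sorted},\qquad
\es+s^{-1}\lesssim R_{\rm sorted}\lesssim \es+s^{-1+\gamma}.
\]
In particular, $R_{\rm adaptive}\asymp R_{\rm sorted}\asymp\es$ whenever $\es\ge s^{-1+\gamma}$.
\end{theorem}

At $s=k$, the threshold $\es\approx 1/s$ reads $k\approx n^{1/3}$, or $\es\approx n^{-1/3}$. Thus the threshold of \cite{Han21} is one end of a family of thresholds indexed by the memory. Theorem \ref{thm:adaptive} puts no condition on $\widehat p$. Its lower bounds hold for every summary computed without knowledge of $F$, even when $F(p)$ is later estimated from the summary by a rule other than plug-in. So polylogarithmic memory suffices for any one property, whereas adaptation needs memory polynomial in $1/\eps$.

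\begin{theorem}\label{thm:entropy}
Under Assumption \ref{assump},
\[
\frac{k}{n\log s}+\sqrt{\frac{k}{ns}}\ \lesssim\ R_H\ \lesssim\ \frac{k}{n\log s}+\Lambda^3\sqrt{\frac{k}{ns}}.
\]
\end{theorem}

For the lower bounds in all three theorems, the condition $s\ge\Lambda^{C_0}$ can be relaxed to $s\ge\max\{\Lambda,C_0\}$. The proofs for Theorems \ref{thm:lip} and \ref{thm:entropy} show that an error of the stated order occurs with probability at least $2/5$. These bounds therefore also apply to estimators that must succeed only with probability $2/3$. Solving for $n$ gives the following.

\begin{corollary}\label{cor}
Let $\eps$ be below a small constant, and let $\log^{C_1}(k/\eps)\le s\le k$ for a large enough $C_1=C_1(\gamma)$. The number of samples that an $s$-bit estimator needs for expected error $\eps$ is
\begin{enumerate}
\item $\Theta(k/(\eps^2\log s))$ for $F_{\rm unif}$ and for the hardest property in $\Lip$;
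\item $\Theta(k/(\eps^2\log s))$ for adaptation to $\Lip$ if $\eps\ge s^{-1+\gamma}$;
\item $\Theta(k/(\eps\log s))$ for entropy if $\eps\ge s^{-1+\gamma}$, and $k/(\eps^2s)$ up to a factor $\mathrm{polylog}(k/\eps)$ if $\eps\le 1/s$.
\end{enumerate}
\end{corollary}

At a small constant accuracy, $O(k/\log k)$ samples thus suffice for entropy with $k^\alpha$ bits for every $\alpha>0$, but not with $k^{o(1)}$ bits. With polylogarithmic memory the sample complexity is $\Theta(k/\log\log k)$, which is still sublinear. With a constant number of words, that is $s=O(\log(k/\eps))$, the lower bound gives
\[
n\gtrsim\frac{k}{\eps^2\log(k/\eps)}.
\]
For $\eps\le k^{-c}$ this is the conjecture of \cite{AMNW22} as stated. For larger $\eps$ it is within a factor $O(\log k)$ of $k/\eps^2$.

\subsection{Related Work}\label{sec:related}
\textbf{Property Estimation.} Our priors for the $\log s$ bounds come from the duality between moment matching and polynomial approximation, as in \cite{JVHW15,WY16,JHW18}. Those papers match order $\log k$ moments so that the whole sample cannot separate the priors. We match only order $\log s$ moments, so the whole sample may well separate them and a different argument is needed. Our estimator for a single symbol uses local polynomial approximation as in \cite{HJW18,HO19}, at a lower degree. We combine it with the multilevel Monte Carlo method \cite{Gil08}.

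\vspace{1em}
\noindent\textbf{Estimation with Limited Memory.} For entropy with a constant number of words, \cite{ABIS19} used $(k/\eps^3)\,\mathrm{polylog}(1/\eps)$ samples, and \cite{AMNW22} improved this to $(k/\eps^2)\,\mathrm{polylog}(1/\eps)$. Small-space algorithms for symmetric properties appear in \cite{CLM10}, and sketches of the empirical profile in \cite{CIW24}. Tradeoffs between samples and space are known for the collision probability \cite{CMVW16} and for uniformity testing \cite{DGKR19}. We refer to \cite{BOS24} for a survey, which also covers memory requirements when samples are unlimited. To our knowledge, no earlier lower bound showed that the logarithmic gain needs more than polylogarithmic memory.

\vspace{1em}
\noindent\textbf{Information-Constrained Lower Bounds.} An $s$-bit message carries $O(s)$ information in total about a family of independent variables. This fact underlies the streaming bounds of \cite{DGKR19} and the Fisher information bounds of \cite{BHO20}, and we use it in the form \eqref{eq:budget} below. Reducing a test between two correlated sources to a test against independence, by means of shared randomness, is an idea from \cite{HLPS19}. Our main new steps are the decomposition in Lemma \ref{lem:decomp}, which makes such a reduction possible for moment-matched Poisson mixtures, and the block argument of Section \ref{sec:high}.

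\section{Proof of the Lower Bounds}\label{sec:lower}
In this section $\max\{\Lambda,C_0\}\le s\le k$ and $n\ge k/\log s$. The notation $o(1)$ refers to $s\to\infty$, uniformly in the other parameters.

\subsection{High-level Idea}
If two priors match $L$ moments, each symbol carries information $2^{-\Omega(L)}$ about which prior is in use. A learner who follows $s$ symbols therefore fails once $L$ is a large multiple of $\log s$. The difficulty is that a streaming algorithm need not follow particular symbols. It may store aggregates of all of them. Moreover, under either prior the past of a symbol predicts its future, so the stream is hard to analyze given the memory state.

We remove this dependence by adding common atoms to the two priors. The whole difference between the two laws of a symbol's count can then be written as a small perturbation of the Poisson laws at these atoms. We reveal everything about the symbols that do not sit at an atom. The remaining stream has independent increments, and the perturbation can be seen only by correlating past and future arrivals of the same symbol. This is the task that memory limits.

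For the second entropy bound the two hypotheses differ at the scale of the probabilities themselves. There we cut the stream into blocks of about $k$ samples and show that each block contributes $O(s)$ Fisher information.

\subsection{An Information Inequality for Streams}
Let symbol $i$ arrive according to a Poisson process of rate $\theta_i$, independently over $i$. In order of arrival, the symbols are i.i.d.\ from $p_i=\theta_i/\sum_j\theta_j$, and they are independent of the total number of arrivals.

A \emph{$K$-state machine} is a deterministic rule that assigns to each time $t$ a state $M_t\in[K]$. The initial state is fixed, and for $t<t'$ the state $M_{t'}$ is a function of $M_t$ and the arrivals in $[t,t')$. If the arrivals of some symbols are frozen, we obtain a $K$-state machine for the other symbols.

Fix the seed of an $s$-bit estimator, feed it the first $n$ arrivals, and add a counter. This gives a machine with $K=2^s(n+1)$, so $\log K\le2s$. If the expected number of arrivals is at least $2n$, then at least $n$ arrive with probability $1-o(1)$. The bounds below are uniform in the seed, so we suppress it.

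Suppose that $Y_1,Y_2,\dots$ are independent, that $M$ takes at most $K$ values, and that $r_i(Y_i)$ has mean zero with $|r_i|\le1$. Pinsker's inequality and independence give
\begin{equation}\label{eq:budget}
\sum_i\E\big[\E(r_i(Y_i)\mid M)^2\big]\le2\sum_iI(Y_i;M)\le2\log K.
\end{equation}
Call a function $h$ \emph{$\theta$-centered} if $\nabla h$ is bounded and $\E h(N)=\E[Nh(N)]=0$ for $N\sim\Poi(\theta)$. Such a function has $\E\nabla h(N)=0$, by the identity
\begin{equation}\label{eq:stein}
\E\nabla h(N)=\E[(N-\theta)h(N)]/\theta,
\end{equation}
which holds for every $h$ with bounded increments.

\begin{lemma}\label{lem:stream}
Run a $K$-state machine on $[0,1]$ with rates $\theta_i>0$, and let $N_i$ be the number of arrivals of symbol $i$. Let $h_i$ be $\theta_i$-centered, and put $r_{i,t}(j)=\E\nabla h_i(j+Z)$ with $Z\sim\Poi((1-t)\theta_i)$. Then
\[
\E\Big[\E\Big(\sum_ih_i(N_i)\,\Big|\,M_1\Big)^2\Big]\le2\log K\int_0^1\max_i\theta_i\|r_{i,t}\|_\infty^2\,dt.
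\]
If $\|h_i\|_\infty\le\eta$ and $\theta_i\le\theta$ for all $i$, the integral is at most $C\eta^2\log(2+\theta)$.
\end{lemma}

\begin{proof}
Let $D_{t,i}$ denote the change in a functional caused by adding an arrival of symbol $i$ at time $t$. Let $\mathcal F_t$ be generated by the arrivals before $t$. The covariance identity for Poisson processes \cite{LP11} states that, for square-integrable $A$ and $S$,
\[
\Cov(A,S)=\int_0^1\sum_i\theta_i\,\E\big[\E(D_{t,i}A\mid\mathcal F_t)\,\E(D_{t,i}S\mid\mathcal F_t)\big]\,dt.
\]
Take $S=\sum_ih_i(N_i)$ and $A=\E(S\mid M_1)$, so that $\Cov(A,S)=\Var(A)=\E A^2$.

Future arrivals are independent of the past, so $a_{i,t}=\E(D_{t,i}A\mid\mathcal F_t)$ is a function of $M_t$. Also $\E(D_{t,i}S\mid\mathcal F_t)=r_{i,t}(N_i(t))$, where $N_i(t)$ counts the arrivals before $t$. This variable has mean $\E\nabla h_i(N_i)=0$. Condition on $M_t$ and apply Cauchy--Schwarz:
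\[
\E A^2\le\Big(\int_0^1\sum_i\theta_i\E a_{i,t}^2\,dt\Big)^{1/2}\Big(\int_0^1\sum_i\theta_i\E\big[\E(r_{i,t}(N_i(t))\mid M_t)^2\big]dt\Big)^{1/2}.
\]
The first factor equals $(\E A^2)^{1/2}$, by the covariance identity applied to $(A,A)$. Bounding the second factor by \eqref{eq:budget} proves the first claim.

If $\|h_i\|_\infty\le\eta$, then \eqref{eq:stein} gives $\|r_{i,t}\|_\infty\le\eta\min\{2,((1-t)\theta_i)^{-1/2}\}$. The integrand is then at most $\eta^2\min\{4\theta,1/(1-t)\}$, and the second claim follows.
\end{proof}

\subsection{Moment Matching under a Memory Constraint}

\begin{lemma}\label{lem:decomp}
There is an absolute constant $c_0\in(0,1)$ such that the following holds for all large $L$, with $b=c_0L$. Let $\sigma$ be a signed measure of total variation norm at most $1$ that annihilates all polynomials of degree at most $L$. Assume one of the following:
\begin{enumerate}
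\item[(i)] $\sigma$ is supported on $[0,b]$, and $\calB=\{2b\}$;
\item[(ii)] $\sigma$ is supported on $[\lambda-\sqrt{b\lambda},\lambda+\sqrt{b\lambda}]$ with $\lambda\ge16b$, and $\calB=\{\lambda\pm2\sqrt{b\lambda}\}$.
\end{enumerate}
Then there are $\beta$-centered functions $h_\beta$, for $\beta\in\calB$, with $\|h_\beta\|_\infty\le2^{-L/2}$ and
\[
\Delta(j):=\int\Poi(\theta;j)\,d\sigma(\theta)=\sum_{\beta\in\calB}\Poi(\beta;j)h_\beta(j)\quad\text{for all }j\ge0.
\]
\end{lemma}

\begin{proof}
We have $\sum_j\Delta(j)=\sum_jj\Delta(j)=0$. The function $z\mapsto\Poi(z;j)$ is entire. Suppose that its modulus is at most $Q_j$ on a disc, and that $\sigma$ is supported in the concentric disc of half the radius. Subtracting the Taylor polynomial of degree $L$ and using Cauchy's estimates gives $|\Delta(j)|\le2^{-L}Q_j$.

In case (i), use the disc $|z|\le2b$, on which we may take $Q_j=e^{4b}\Poi(2b;j)$. Then $h_{2b}=\Delta/\Poi(2b;\cdot)$ has the required properties if $c_0$ is small.

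In case (ii), put $\rho=2\sqrt b\ge1$ and $\beta_\pm=\lambda\pm\rho\sqrt\lambda\in[\lambda/2,3\lambda/2]$. On the disc $|z-\lambda|\le\rho\sqrt\lambda$,
\[
|\Poi(z;j)|=e^{|z|-\Re z}\,\Poi(|z|;j)\le e^{\rho^2}\Poi(|z|;j),\qquad |z|\in[\beta_-,\beta_+].
\]
For $x,\beta>0$ we have $\log(\Poi(x;j)/\Poi(\beta;j))\le(x-\beta)(j-\beta)/\beta$. When $x\in[\beta_-,\beta_+]$, this is at most $4\rho^2$ if $\beta=\beta_+$ and $j\ge\lambda$, and also if $\beta=\beta_-$ and $j<\lambda$. Hence, with $\eta=2^{-L}e^{5\rho^2}$,
\[
|\Delta(j)|\le\eta\,\Poi(\beta_+;j)\quad(j\ge\lambda),\qquad |\Delta(j)|\le\eta\,\Poi(\beta_-;j)\quad(j<\lambda).
\]

It remains to center the two pieces. The piece $\Delta(j)\one\{j\ge\lambda\}$ has mass at most $\eta$, and first moment about $\lambda$ at most $3\rho\eta\sqrt\lambda$, in absolute value. Let $q$ and $q'$ be the uniform laws on two consecutive runs of $\lceil\sqrt\lambda\rceil$ integers, the first starting at $\lceil\lambda\rceil$. Then some $\xi=aq+a'(q'-q)$ with $|a|,|a'|\lesssim\rho\eta$ has the same mass and first moment as this piece. On the support of $\xi$, Stirling's formula gives
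\[
\Poi(\beta_\pm;j)\gtrsim j^{-1/2}e^{-(j-\beta_\pm)^2/\beta_\pm}\gtrsim\lambda^{-1/2}e^{-C\rho^2}.
\]
Define
\[
h_{\beta_+}(j)=\frac{\Delta(j)\one\{j\ge\lambda\}-\xi(j)}{\Poi(\beta_+;j)},\qquad
h_{\beta_-}(j)=\frac{\Delta(j)\one\{j<\lambda\}+\xi(j)}{\Poi(\beta_-;j)}.
\]
Both functions are centered and bounded by $2^{-L}e^{C\rho^2}$. This is at most $2^{-L/2}$ if $c_0$ is small.
\end{proof}

\begin{lemma}\label{lem:lift}
In the setting of Lemma \ref{lem:decomp}, let $\mu_0,\mu_1$ be priors with $\mu_1-\mu_0=\sigma$, each having mass at least $\alpha$ at every point of $\calB$. Under hypothesis $a\in\{0,1\}$, let the rates of some symbols be i.i.d.\ from $\mu_a$. Let the other rates be fixed and independent of $a$. For every $K$-state machine on $[0,1]$, the two laws of $M_1$ are within total variation distance
\[
C\alpha^{-1}2^{-L/2}\sqrt{\log K\cdot\log(2+\max\calB)}.
\]
\end{lemma}

\begin{proof}
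Interpolate by $\mu_\tau=\mu_0+\tau\sigma$ for $\tau\in[0,1]$. Then $\mu_\tau-\alpha\sum_{\beta\in\calB}\delta_\beta$ is nonnegative. So we can generate a rate from $\mu_\tau$ as follows. For each $\beta\in\calB$, with probability $\alpha$ the symbol is declared \emph{active} and given rate $\beta$. Otherwise its rate is drawn from the normalized remainder.

Whatever the rate, the arrival times of a symbol are i.i.d.\ uniform given their number. Let $A\in[0,1]$ be a function of $M_1$. By the product rule, $\frac{d}{d\tau}\E_\tau A$ is a sum over the random symbols, in which the law of that symbol's count is replaced by $\Delta$. By Lemma \ref{lem:decomp},
\[
\frac{d}{d\tau}\E_\tau A=\frac1\alpha\,\E_\tau\Big[A\sum_{i\text{ active}}h_{\theta_i}(N_i)\Big].
\]
Condition on the set of active symbols, their rates, and the arrivals of all other symbols. The active symbols then drive a $K$-state machine with fixed rates. Apply Cauchy--Schwarz and Lemma \ref{lem:stream}, and integrate over $\tau$.
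\end{proof}

\subsection{Proof of the Lower Bounds Involving \texorpdfstring{$\log s$}{log s}}
We show that $R_{F_{\rm unif}}\gtrsim\es$, and that $R_H\gtrsim\es^2$ when $n\le ks$. For $n>ks$ we have $\es^2\le\sqrt{k/(ns)}$, so the bound of Section \ref{sec:high} covers that range.

For a continuous function $\varphi$ on a compact interval $I\subset[0,\infty)$, let
\[
\calE(\varphi;I)=\inf_{\deg P\le L}\ \sup_{u\in I}\frac{|\varphi(u)-P(u)|}{1+u}.
\]

\begin{lemma}\label{lem:approx}
For $L\ge3$:
\begin{enumerate}
\item[(a)] $\calE(|u-1|;[1-\sqrt B,1+\sqrt B])\gtrsim\sqrt B/L$ if $0<B\le1/16$;
\item[(b)] $\calE(|u-1|;[0,B])\gtrsim\sqrt B/L$ if $8\le B\le L^2$;
\item[(c)] $\calE(u\log u;[0,B])\gtrsim B/L^2$ if $0<B\le L^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use two classical results of Bernstein \cite{DL93,Tim63}. First, every polynomial of degree $d\ge1$ differs from $|x|$ by at least $c/d$ somewhere on $[-1,1]$. This gives (a). Second, a polynomial of degree $d$ that is bounded by $1$ on $[-1,1]$ has modulus at most $\max_\pm|w\pm\sqrt{w^2-1}|^d$ at $w\in\mathbb C$.

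Suppose that $\deg P\le L$ and $|P(t)|\le2(1+t)^2$ on $[0,B]$, where $B\ge8$. The polynomial $(P(t)-(1-t)P(0)-tP(1))/(t(t-1))$ is bounded by $C$ on $[2,B]$. Rescaling this interval to $[-1,1]$ sends the disc $|z|\le2$ to within $C/B$ of $-1$. The second result therefore gives
\begin{equation}\label{eq:growth}
|P(z)|\le Ce^{CL/\sqrt B}\qquad(|z|\le2).
\end{equation}

For (b), let $P$ have weighted error $\delta\le1$, so that \eqref{eq:growth} applies. Take $d=\lceil AL/\sqrt B\rceil$ with $A$ a large constant. The Taylor polynomial of $P$ at $1$ of degree $d$ is within $Ce^{CL/\sqrt B}2^{-d}\le C2^{-d/2}$ of $P$ on $[1/2,3/2]$. Hence $c/d\le\frac52\delta+C2^{-d/2}$, which gives $\delta\gtrsim1/d$.

For (c), substitute $u=Bt/L^2$. A weighted error of $\delta B/L^2$ yields a polynomial $P$ with $|P(t)-t\log t|\le\delta(1+t)$ on $[0,L^2]$. If $\delta\le1$, then \eqref{eq:growth} on this interval gives $|P''|\le C$ on $[0,1]$. Comparing second differences at $0,h,2h$, for $h\le1/2$, gives $2h\log2\le Ch^2+8\delta$. Taking $h$ to be a small constant shows $\delta\gtrsim1$.
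\end{proof}

\noindent\textbf{Choice of the priors.} Let $L=\lceil4\log_2s\rceil$, $\lambda=4n/k$ and $B=c_0L/\lambda$, so that $B\le L^2$. We write the rates as $\theta_i=\lambda U_i$.
\begin{itemize}
\item For entropy, take $\varphi(u)=-u\log u$ and $I=[0,B]$. Since $n\le ks$, we have $B\ge1/s$.
\item For $F_{\rm unif}$, take $\varphi(u)=|u-1|$. If $1/16<B<8$, first multiply $\lambda$ by $128$ and update $B$. Then take $I=[0,B]$ if $B\ge8$, and $I=[1-\sqrt B,1+\sqrt B]$ if $B\le1/16$.
\end{itemize}
After multiplication by $\lambda$, the two types of interval are those of cases (i) and (ii) in Lemma \ref{lem:decomp}. By Lemma \ref{lem:approx}, $\delta:=\calE(\varphi;I)$ satisfies $\delta\gtrsim\es^2$ for entropy and $\delta\gtrsim\es$ for $F_{\rm unif}$.

By the Hahn--Banach theorem, there is a signed measure $\sigma=\sigma^+-\sigma^-$ on $I$ that annihilates polynomials of degree at most $L$ and satisfies
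\[
\int(1+u)\,d|\sigma|=1,\qquad\int\varphi\,d\sigma=\delta.
\]
The parts $\sigma^\pm$ have the same mass and the same first moment, each at most $1/2$. Complete them to probability measures $\mu_1=\sigma^++\omega$ and $\mu_0=\sigma^-+\omega$ as follows. In case (i), $\omega$ has mass $1/(2+4B)$ at $2B$ and its remaining mass at $0$. In case (ii), $\omega$ is divided equally between $1\pm2\sqrt B$. The two priors have a common mean of at most $3/2$.

Draw $\lfloor k/2\rfloor$ of the $U_i$ independently from $\mu_a$. Give the others one fixed value in $[1/2,2]$, chosen so that $\E\sum_iU_i=k$.

\vspace{1em}
\noindent\textbf{Indistinguishability.} Lemma \ref{lem:lift} applies with $\alpha\gtrsim L^{-2}$. Since $2^{-L/2}\le s^{-2}$ and $\Lambda\le s$, the two laws of the final state are within total variation distance $O(L^2/s)=o(1)$.

\vspace{1em}
\noindent\textbf{Separation.} Let $\bar U$ and $\bar\varphi$ be the averages of $U_i$ and $\varphi(U_i)$ over $i\in[k]$. For $p_i=U_i/(k\bar U)$,
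\[
|F_{\rm unif}(p)-\bar\varphi|\le|\bar U-1|,\qquad H(p)=\log k+\log\bar U+\bar\varphi/\bar U.
\]
The random $U_i$ lie in an interval of length $w$, where $w=2B$ in case (i) and $w=4\sqrt B$ in case (ii). On this interval $\varphi$ oscillates by $O(wL)$. In all cases $\delta\gtrsim w/L^2$ and $|\E\bar\varphi|\lesssim L$. Since $L\lesssim\log k$, Chebyshev's inequality gives
\[
|\bar U-1|+|\bar\varphi-\E\bar\varphi|\le wk^{-1/3}
\]
with probability $1-o(1)$. On this event the total rate is at least $2n$. Also, the property equals $\E\bar\varphi+o(\delta)$, plus $\log k$ in the case of entropy.

The two values of $\E\bar\varphi$ differ by at least $\delta/3$. An estimate within $\delta/10$ of the property would thus identify the hypothesis. So under one of the two priors the error exceeds $\delta/10$ with probability at least $1/2-o(1)$. This proves both bounds.

\subsection{Proof of the High Accuracy Lower Bound for Entropy}\label{sec:high}
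We show that $R_H\gtrsim\sqrt{k/(ns)}$ for $n\ge k$. For $n<k$ this term is at most a constant times $\es^2$.

Let $V$ be uniform on $\{\pm1\}^k$, and let $\theta_i=1+\tau V_i$ with $\tau\in[1/4,1/2]$. Run the machine on $[0,T]$ with $T=\lceil4n/k\rceil$, so the expected number of arrivals is at least $2n$. We claim that for every function $A=A(V,M_T)\in[0,1]$,
\begin{equation}\label{eq:fisher}
\Big|\frac{d}{d\tau}\E_\tau A\Big|\lesssim\sqrt{T\log K}.
\end{equation}

The claim implies the bound as follows. Take $\tau_0=1/4$ and $\tau_1=\tau_0+c/\sqrt{Ts}$ with $c$ small. The two laws of $(V,M_T)$ are then within total variation distance $1/10$. The entropy of $p$ is a smooth function of $\tau$ and $\bar V=k^{-1}\sum_iV_i$. At $\bar V=0$ its derivative in $\tau$ is $-\frac12\log\frac{1+\tau}{1-\tau}\le-\frac14$. So with probability $1-o(1)$ over $V$, the entropies at $\tau_0$ and $\tau_1$ differ by at least $(\tau_1-\tau_0)/5$. Consider the test that knows $V$ and selects the value closer to the estimate. Its two error probabilities sum to at least $9/10$. Hence the estimation error is $\gtrsim1/\sqrt{Ts}$ with probability at least $2/5$ under one of the hypotheses.

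\vspace{1em}
\noindent\textbf{Reduction to one block.} Let $N_{ij}$ be the count of symbol $i$ in $[j-1,j)$. Then
\[
\frac{d}{d\tau}\E_\tau A=\E\Big[A\sum_{j=1}^TS_j\Big],\qquad S_j=\sum_iV_i\Big(\frac{N_{ij}}{\theta_i}-1\Big).
\]
Given $V$, the blocks are independent, and $M_j$ is a function of $M_{j-1}$ and block $j$. Therefore
\[
\E(S_j\mid V,M_0,\dots,M_T)=\E(S_j\mid V,M_{j-1},M_j)=:\bar S_j.
\]
The $\bar S_j$ are martingale differences. By Cauchy--Schwarz, \eqref{eq:fisher} follows once we show that $\E\bar S_j^2\lesssim\log K$.

Fix $j$ and write $N_i=N_{ij}$. Define
\[
d_\theta(N)=\frac{\one\{N=1\}}{\Poi(\theta;1)}-\frac{\one\{N=0\}}{\Poi(\theta;0)},
\]
and split $S_j=S'+S''$, where
\[
S'=\sum_iV_i\Big(\frac{N_i}{\theta_i}-1-d_{\theta_i}(N_i)\Big),\qquad S''=\sum_iV_id_{\theta_i}(N_i).
\]

\noindent\textbf{The term $S'$.} Under $\Poi(\theta)$, both $N/\theta-1$ and $d_\theta(N)$ have mean $0$ and covariance $1$ with $N$. So the $i$th summand of $S'$ is $\theta_i$-centered. Its increments are $O(1)$ because $\theta_i\in[1/2,3/2]$. Lemma \ref{lem:stream}, applied conditionally on $(V,M_{j-1})$, gives $\E[\E(S'\mid V,M_{j-1},M_j)^2]\lesssim\log K$.

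\vspace{1em}
\noindent\textbf{The term $S''$.} Both $\Poi(\theta_i;0)$ and $\Poi(\theta_i;1)$ are at least $1/5$, so block $j$ can be generated as follows. Put each symbol in a set $\calA$ with probability $2/5$, independently of $V$ and of the past. A symbol in $\calA$ has count $(1+\xi_i)/2$, where $\xi_i$ is a fresh uniform sign. The other counts come from the normalized residual laws. Arrival times are uniform. With this construction,
\[
S''=5\,\E\big(\langle V_\calA,\xi_\calA\rangle\mid V,\text{all arrivals}\big).
\]

Let $G$ consist of $\calA$, $V_{\calA^c}$, and the arrivals in block $j$ of the symbols outside $\calA$. Given $(G,M_{j-1})$, the pair $(\xi_\calA,M_j)$ is independent of $V_\calA$. Put $\bar\xi=\E(\xi_\calA\mid G,M_{j-1},M_j)$. Jensen's inequality gives
\[
\E\big[\E(S''\mid V,M_{j-1},M_j)^2\big]\le25\,\E\langle V_\calA,\bar\xi\rangle^2=25\,\E\big[V_\calA^\top J_{G,M_{j-1}}V_\calA\big].
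\]
Here $J_{G,m}$ is the second moment matrix of $\bar\xi$ given $G$, when the block is started in state $m$. It satisfies $0\preceq J_{G,m}\preceq I$. By \eqref{eq:budget}, it also satisfies $\operatorname{tr}J_{G,m}\le2\log K$.

Given $G$ alone, $V_\calA$ is uniform. For $J=J_{G,m}$ and an independent standard Gaussian vector $g$,
\[
\E\,e^{V_\calA^\top JV_\calA/4}=\E\,e^{\langle J^{1/2}g,V_\calA\rangle/\sqrt2}\le\E\,e^{g^\top Jg/4}=\det(I-J/2)^{-1/2}\le e^{\operatorname{tr}J/2}\le K.
\]
Summing over the $K$ values of $m$ and using Jensen's inequality gives $\E\max_mV_\calA^\top J_{G,m}V_\calA\le8\log K$. This bounds the contribution of $S''$ and proves \eqref{eq:fisher}.

\subsection{Proof of the Adaptation Lower Bounds}
Both adaptive risks are at least $R_{F_{\rm unif}}\gtrsim\es$. For the remaining terms, let $D=\lfloor s/2\rfloor$ and $m=\lfloor k/(2D)\rfloor$, and let $v$ be uniform on $[0,1]^D$. Define $p_v$ as follows. For each $j\in[D]$ and each choice of sign, give $m$ symbols the probability
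\[
\frac1k\Big(1\pm\frac{j-v_j}{2D}\Big).
\]
Give all other symbols probability $1/k$.

For $\zeta\in\{\pm1\}^D$, let $f_\zeta$ have slope $\zeta_j$ on $[\frac1k(1+\frac{j-1}{2D}),\frac1k(1+\frac j{2D})]$ and slope $0$ elsewhere. The corresponding property $F_\zeta\in\Lip$ satisfies
\[
|F_\zeta(p_v)-F_\zeta(p_{v'})|=\frac{m}{2Dk}|\langle\zeta,v-v'\rangle|\ge\frac{|\langle\zeta,v-v'\rangle|}{8D^2}.
\]

Let $v'$ be a conditionally independent copy of $v$ given the final state and the seed, and put $\delta=\E\|v-v'\|_1/D$. Data processing gives $I(v;v')\le s\log2$. On the other hand, $v$ has differential entropy $0$. The Laplace law maximizes entropy for a given first absolute moment, so $v-v'$ has differential entropy at most $D\log(2e\delta)$. Hence $I(v;v')\ge-D\log(2e\delta)$, and so $\delta\gtrsim1$.

Let $\widehat F_\zeta$ be any functions of the final state and the seed. By the triangle inequality,
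\[
\E\max_\zeta|\widehat F_\zeta-F_\zeta(p_v)|\ge\frac{\E\|v-v'\|_1}{16D^2}\gtrsim\frac1s.
\]
Averaging over $\zeta$ instead and using Khintchine's inequality,
\[
\max_\zeta\E|\widehat F_\zeta-F_\zeta(p_v)|\gtrsim\frac{\E\|v-v'\|_2}{D^2}\ge\frac{\delta}{D^{3/2}}\gtrsim s^{-3/2}.
\]
This completes the proof of all the lower bounds.

\section{Proof of the Upper Bounds}\label{sec:upper}
The estimator follows a small random set of symbols at a time. To keep the sampling error below the target, we write the property as a telescoping sum over batch lengths. Short batches have large increments but can be repeated often, and long batches have small increments. Only the longest batch needs polynomial approximation. We assume $f(0)=0$, which changes $F$ by a known constant.

\vspace{1em}
\noindent\textbf{Step I: a single symbol.} Let $N\ge L$, with $L$ larger than an absolute constant. If $f$ is $1$-Lipschitz, extend it by $f(t)=f(1)$ for $t\ge1$, and put
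\[
\kappa(x)=\sqrt{\frac xN}+\frac1N,\qquad e(x)=\sqrt{\frac x{NL}}+\frac1{NL}.
\]
If $f(t)=-t\log t$, put $\kappa(x)=1/N$ and $e(x)=1/(NL)$.

\begin{lemma}\label{lem:local}
In both cases there is a function $g$ with $|g|\le(CN)^{L+1}$ such that, for all $x\in[0,1]$ and independent $Y,Z\sim\mathrm{Bin}(N,x)$,
\[
|\E g(Y,Z)-f(x)|\lesssim e(x),\qquad\E\big(g(Y,Z)-f(Z/N)\big)^2\le e^{CL}\kappa(x)^2.
\]
In the Lipschitz case, $g$ depends linearly on $f$.
\end{lemma}

\begin{proof}
Let $A\ge1$ be an absolute constant, to be chosen below. In this proof $\lesssim$ may depend on $A$, but $C$ does not. For $0\le y\le N$ let
\[
I_y=\{t\ge0:|\sqrt{Nt}-\sqrt y|\le A\sqrt L\}=[t_-,t_+],
\]
with center $t_0$ and half-length $w$. For $t\in I_y$ we have $w\lesssim\sqrt{tL/N}+L/N$.

We first choose a polynomial $P_y$ of degree at most $L$ with $|P_y(t)-f(t)|\lesssim e(t)$ on $I_y$. The approximation results used here are in \cite{DL93,Tim63}.
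\begin{itemize}
\item For Lipschitz $f$, convolve $\vartheta\mapsto f(t_0+w\cos\vartheta)$ with the Jackson kernel. This is an even nonnegative trigonometric polynomial of degree at most $L$, with integral $1$ and second moment $O(L^{-2})$. The result is linear in $f$, and its error is $O(\sqrt{(t-t_-)(t_+-t)}/L+w/L^2)$. This is $O(e(t))$, because $(t-t_-)(t_+-t)\le2w\min\{t,2w\}\lesssim tL/N$.
\item For entropy, take the best uniform approximation on $I_y$. If $t_-\le L/N$, then $t_+\lesssim L/N$, and the classical error bound $O(t_+/L^2)$ for $t\log t$ on $[0,t_+]$ suffices. Otherwise Jackson's theorem gives error $O(w^2\sup_{I_y}|f''|/L^2)=O(w^2/(t_-L^2))=O(1/(NL))$.
\end{itemize}
Let $g(y,Z)$ be the unique unbiased estimator of $P_y(x)$ based on $Z$.

Fix $x$, and put $\varrho(t)=\sqrt N|\sqrt t-\sqrt x|$ and $d=\varrho(y/N)$. There is an affine function $\ell$ such that
\begin{equation}\label{eq:affine}
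|f(t)-\ell(t)|+e(t)\lesssim\kappa(x)(1+\varrho(t))^4\qquad(t\ge0).
\end{equation}
For Lipschitz $f$, take the constant $f(x)$. For entropy, take the tangent at $x'=x+1/N$, and use $|f(t)-\ell(t)|\le(t-x')^2/x'$.

By \eqref{eq:affine}, $\sup_{I_y}|P_y-\ell|\lesssim\kappa(x)L^2(1+d)^4$. Expand $P_y-\ell$ in powers of $(t-t_0)/w$. The sum of the absolute values of the coefficients is at most $C^L$ times this supremum.

Write $Z$ as a sum of $N$ Bernoulli variables $Z_r$. The unbiased estimator of $(x-t_0)^j$ is the average of $\prod_{r\in S}(Z_r-t_0)$ over all sets $S$ of size $j$. Since $w\ge1/(2N)$, this gives the stated bound on $|g|$ once $A$ is fixed. Expanding the average in the orthogonal products of the $Z_r-x$ shows that its second moment is
\[
\sum_{i=0}^j\binom ji^2\binom Ni^{-1}(x(1-x))^i(x-t_0)^{2(j-i)}\le\Big(|x-t_0|+\sqrt{Lx/N}\Big)^{2j}.
\]
We have $2Nw\ge\sqrt L(\sqrt y+\sqrt L)$, $N|x-t_0|\le Nw+d(2\sqrt y+d)$, and $\sqrt{Nx}\le\sqrt y+d$. So $|x-t_0|+\sqrt{Lx/N}\le Cw(1+d/\sqrt L)^2$. Also $(1+d/\sqrt L)^{2L}\le e^{8L+d^2/8}$. Therefore, for an absolute constant $C_2$ not depending on $A$,
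\begin{equation}\label{eq:rms}
\big[\E(g(y,Z)-\ell(Z/N))^2\big]^{1/2}\lesssim\kappa(x)L^2(1+d)^4e^{C_2L+d^2/8}.
\end{equation}

The Chernoff bound gives $\mathbb P(\varrho(Y/N)\ge u)\le2e^{-u^2}$, and the same holds for $Z$. Together with \eqref{eq:affine} and \eqref{eq:rms}, this proves the second moment bound.

For the bias, if $d\le A\sqrt L$ then $x\in I_y$, so $|P_y(x)-f(x)|\lesssim e(x)$. For the other values of $y$, use \eqref{eq:affine}, \eqref{eq:rms} and $\one\{d>A\sqrt L\}\le e^{(d^2-A^2L)/4}$. Their total contribution is $O(\kappa(x)L^2e^{(C_2-A^2/4)L})$. With $A^2=4(C_2+1)$, this is $O(\kappa(x)/L)=O(e(x))$.
\end{proof}

\noindent\textbf{Step II: the streaming estimator.} Let $N=2^J$ be the largest power of two not exceeding $n/8$, and let $m=\lfloor s/\Lambda^2\rfloor$. Take $L=\lfloor c\gamma\log s\rfloor$, with $c$ small enough that the factor $e^{CL}$ in Lemma \ref{lem:local} is at most $s^{\gamma/4}$. By Assumption \ref{assump} we may suppose that $\Lambda^{10}\le s^{\gamma/4}$. Define
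\[
g_j(y,z)=f\Big(\frac{y+z}{2^{j+1}}\Big)-f\Big(\frac z{2^j}\Big)\quad(0\le j<J),\qquad g_J(y,z)=g(y,z)-f\Big(\frac zN\Big).
\]
For each level $j=0,\dots,J$, process $R_j=\lceil2^{J-j}/J\rceil$ batches, each consisting of two halves of $2^j$ fresh samples. For each batch:
\begin{enumerate}
\item choose a uniformly random set $S\subset[k]$ of size $m$;
\item record the counts $Y_i,Z_i$ of each $i\in S$ in the two halves;
\item add $\frac{k}{mR_j}\sum_{i\in S}g_j(Y_i,Z_i)$ to an accumulator, whose initial value is $f(1)$.
\end{enumerate}
The estimate $\widehat F$ is the final value of the accumulator.

This uses at most $8N\le n$ samples. The set and its counters take $O(m\Lambda)$ bits, which is at most $s/2$. Rounding each increment to a multiple of $(nk)^{-4}$ makes the accumulator fit in $O(\Lambda^2)$ bits. The total rounding error is at most $n(nk)^{-4}$, and we ignore it.

Since $\sum_i\E f(\mathrm{Bin}(1,p_i))=f(1)$, the expectations telescope, and $\E\widehat F$ is the sum over the symbols of the expectations of $g$. By Lemma \ref{lem:local},
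\[
|\E\widehat F-F(p)|\lesssim\sum_ie(p_i)\lesssim
\begin{cases}\es&\text{for }F\in\Lip,\\ \es^2&\text{for entropy.}\end{cases}
\]

For the variance we need the following fact. If $G_i$ is a function of the indicators $(\one\{X_t=i\})_t$, then
\begin{equation}\label{eq:decor}
\Var\Big(\sum_iG_i\Big)\le4\sum_i\Var(G_i).
\end{equation}
To see this, expand each $G_i$ in the orthonormal products of its standardized indicators. For $i\ne i'$, products over different index sets are uncorrelated. Products over a common set of size $r\ge1$ have correlation of modulus $(p_ip_{i'}/((1-p_i)(1-p_{i'})))^{r/2}$. So if $p_i,p_{i'}\le1/2$,
\[
|\Cov(G_i,G_{i'})|\le2\sqrt{p_ip_{i'}\Var(G_i)\Var(G_{i'})}.
\]
By Cauchy--Schwarz, \eqref{eq:decor} holds with constant $3$ for the symbols with $p_i\le1/2$. At most one symbol remains, and including it raises the constant to at most $4$.

Given the data, the random set $S$ contributes variance at most $(k/m)\sum_ig_j(Y_i,Z_i)^2$ to $(k/m)\sum_{i\in S}g_j(Y_i,Z_i)$. With \eqref{eq:decor}, the variance of this sum is at most $(5k/m)\sum_i\E g_j(Y_i,Z_i)^2$.

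Let $\Gamma$ be the Lipschitz constant of $f$ on the multiples of $1/N$ in $[0,1]$. Thus $\Gamma\le1$ for $F\in\Lip$, and $\Gamma\lesssim\Lambda$ for entropy. For $j<J$ we have $\E g_j(Y_i,Z_i)^2\le\Gamma^2p_i2^{-j}$. The batches are independent, so
\[
\Var(\widehat F)\lesssim\frac km\Big(\frac{\Gamma^2J^2}{N}+s^{\gamma/4}\sum_i\kappa(p_i)^2\Big).
\]
For $F\in\Lip$ we have $\sum_i\kappa(p_i)^2\lesssim(\log s)/N$, and hence
\begin{equation}\label{eq:var}
\Var(\widehat F)\lesssim\es^2\,s^{-1+\gamma/2}.
\end{equation}
For entropy we have $\sum_i\kappa(p_i)^2=k/N^2$, and hence $\Var(\widehat F)\lesssim\Lambda^6k/(ns)+\es^4$. This proves the upper bounds in Theorems \ref{thm:lip} and \ref{thm:entropy}.

\vspace{1em}
\noindent\textbf{Step III: adaptation.} By discarding samples if necessary, we may assume $\es\gtrsim s^{-1+\gamma}$, and it suffices to show $R_{\rm sorted}\lesssim\es$. Consider the grid
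\[
x_r=\min\Big\{1,\frac{(1+\es)^r-1}{k}\Big\},\qquad0\le r\le D,
\]
where $D$ is the first index with $x_D=1$. Then $D\lesssim\Lambda/\es\lesssim\Lambda s^{1-\gamma}$. For $1\le r\le D$, let $\phi_r(x)$ be the length of $[0,x]\cap[x_{r-1},x_r]$, and let $\Phi_r(p)=\sum_i\phi_r(p_i)$.

The piecewise linear interpolant of a $1$-Lipschitz $f$ on this grid has the form $\sum_r\zeta_r\phi_r$ with $|\zeta_r|\le1$. It differs from $f(x)$ by at most $\es(x+1/k)$. Hence, for $p,q\in\calM_k$,
\begin{equation}\label{eq:grid}
\sup_{F\in\Lip}|F(q)-F(p)|\le4\es+\sum_r|\Phi_r(q)-\Phi_r(p)|.
\end{equation}

Run Step II for all the $\Phi_r$ at once, with the same batches and the same random sets. The accumulators take $O(D\Lambda^2)$ bits, which is at most $s/2$. The estimator is linear in $f$. So for any signs $\zeta_r$, the combination $\sum_r\zeta_r\widehat\Phi_r$ is the estimator of the $1$-Lipschitz property $\sum_r\zeta_r\Phi_r$.

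Choosing $\zeta_r$ to be the signs of the biases gives $\sum_r|\E\widehat\Phi_r-\Phi_r(p)|\lesssim\es$. Averaging \eqref{eq:var} over uniform random signs gives $\sum_r\Var(\widehat\Phi_r)\lesssim\es^2s^{-1+\gamma/2}$. By Cauchy--Schwarz,
\[
\E\sum_r|\widehat\Phi_r-\Phi_r(p)|\lesssim\es+\es\sqrt{Ds^{-1+\gamma/2}}\lesssim\es.
\]
Finally, let $\widehat p$ minimize $\sum_r|\Phi_r(q)-\widehat\Phi_r|$ over $q\in\calM_k$. Then
\[
\sum_r|\Phi_r(\widehat p)-\Phi_r(p)|\le2\sum_r|\widehat\Phi_r-\Phi_r(p)|,
\]
and \eqref{eq:grid} completes the proof of Theorem \ref{thm:adaptive}.

\section{Conclusion and Open Problems}\label{sec:conclusion}
With $s$ bits of memory, the gain over the empirical distribution is of order $\log s$, and a single adaptive estimator obtains it down to accuracy about $1/s$. Three questions remain. First, the two bounds on the high accuracy term for entropy differ by a polylogarithmic factor, and our estimators need more than a constant number of words. Second, we have located the threshold for $R_{\rm sorted}$, but have not determined $R_{\rm adaptive}$ in the window $s^{-3/2}\ll\es\ll s^{-1}$. Third, Lemma \ref{lem:stream} relies on the samples being read once. We expect that $r$ passes over the same sample replace $\log s$ by $\log(rs)$ as long as $rs\le k$, but we have not proved this.

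\end{document}
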